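\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}

\title[Log-concavity up to a bounded power]{Okounkov's log-concavity conjecture holds up to a bounded power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Okounkov's log-concavity conjecture for Littlewood-Richardson coefficients becomes true when the exponent $2$ is replaced by an absolute constant.
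\end{abstract}
\maketitle

\section{Introduction}

For a triple of partitions $\tau=(\lambda,\mu,\nu)$, let $c(\tau)$ be the Littlewood-Richardson coefficient $c^{\lambda}_{\mu,\nu}$. Okounkov \cite[Conjecture 1]{Oko} proposed that $\log c$ should be a concave function. The midpoint form of his conjecture reads:

\begin{conjecture}[\textbf{Okounkov}]\label{conj-oko}
If $\tau'+\tau''=2\tau$, then $c(\tau')\,c(\tau'')\le c(\tau)^2$.
\end{conjecture}

With $\tau''=0$, this predicts that $c(2\tau)$ is controlled by $c(\tau)$, whatever the number and size of the parts. Such control would give a common explanation of two theorems: $c(\tau)=0$ implies $c(N\tau)=0$ (saturation, see \cite{KT,DW}), and $c(\tau)=1$ implies $c(N\tau)=1$ (Fulton's conjecture, see \cite{KTW,Bel}). Chindris, Derksen and Weyman \cite{CDW} disproved Conjecture \ref{conj-oko} by finding triples with
\[
c(\tau)=\binom{n+2}{2}\quad\text{and}\quad c(2\tau)=\binom{n+5}{5}.
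\]

Parts of Okounkov's picture have survived. Log-concavity holds asymptotically \cite[Section 3.5]{Oko}, and it holds for Kostka numbers along root directions \cite{HMMS}. The predicted Schur positivity statements were proved in \cite{LPP} and recently strengthened in \cite{Spe,LN}. These results concern large dilations or special directions. As for the control of $c(2\tau)$ by $c(\tau)$, the case $c(\tau)=2$, conjectured in \cite{KTT}, was settled by Ikenmeyer \cite{Ike} and Sherman \cite{She}. For $c(\tau)\ge3$ we know of no published bound that depends on $c(\tau)$ alone.

We show that the conjecture is wrong only in its exponent:

\begin{theorem}\label{thm-main}
Let $\tau,\tau',\tau''$ be triples of partitions, with any number of parts.
\begin{enumerate}
\item We have $c(2\tau)\le c(\tau)^{5000}$.
\item If $\tau'+\tau''=2\tau$, then $c(\tau')\,c(\tau'')\le c(\tau)^{10000}$.
\item For every integer $N\ge1$, we have $c(N\tau)\le c(\tau)^{(2N)^{13}}$.
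\end{enumerate}
\end{theorem}

Thus doubling a triple changes $\log c$ by at most a bounded factor. Saturation and Fulton's conjecture are the cases $c(\tau)=0$ and $c(\tau)=1$ of statement (3). Our exponents are surely far from the best ones. The exponent in (3) cannot be smaller than $N^2$ (Remark \ref{rmk-lower}). We expect that $N^2$ is correct, but we have not been able to prove this.

The proof counts half-integer hives. We attach to each of them a pair of integer hives by moving closed loops of its honeycomb. This kind of move goes back to Knutson, Tao and Woodward \cite{KT,KTW} (see also \cite{MPW}), and it was turned into a theory of flows by B\"urgisser and Ikenmeyer \cite{BI,Ike}. The new point is to measure the information lost in the rounding. We bound it by the cycle spaces of certain cubic graphs. We then show, by rounding a second time on the other side of the Legendre transform, that these cycle spaces produce exponentially many integer hives.

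The paper is arranged as follows. Section \ref{sec-hives} recalls hives and their Legendre transforms, and Section \ref{sec-round} describes the rounding. The main estimates are in Section \ref{sec-count}. In Section \ref{sec-proof}, we deduce Theorem \ref{thm-main}, extend it to parabolic Kostka numbers (Corollary \ref{cor-multi}), and discuss the exponent.

\subsection*{Notations}
Partitions are padded with zeros, and they are added and scaled part by part. The same goes for triples. The sum of the parts of $\lambda$ is $|\lambda|$. We write $c^{\gamma}_{\lambda(1),\dots,\lambda(m)}$ for the coefficient of the Schur function $s_\gamma$ in $s_{\lambda(1)}\cdots s_{\lambda(m)}$. All logarithms are to base $2$.

\section{Hives and the Legendre transform}\label{sec-hives}

For background on hives we refer to \cite{KT} and \cite{Bu}. We change the usual sign, so that our hives are convex.

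\subsection{Generalities}
Let $\Lambda$ be the triangular lattice in a Euclidean plane $E$. The dual lattice $\Lambda^*\subset E^*$ is triangular as well. Each of the two planes is cut into unit triangles, which we simply call \emph{triangles}; their sides are called \emph{edges}. The lines of the triangulation of $E$ are the lines $\langle d,z\rangle=j$, where $j\in\ZZ$ and $d$ is a shortest nonzero vector of $\Lambda^*$. The same holds with the planes exchanged, and all the definitions below apply in both planes.

A \emph{domain} is either the whole plane or an equilateral triangle tiled by unit triangles. Whenever $e=uv$ is an edge, we denote by
\[
T=uvx\quad\text{and}\quad T'=uvy
\]
the two triangles that contain it. For a function $q$ on the lattice points of a domain and an interior edge $e$, put
\[
Dq(e)=q(x)+q(y)-q(u)-q(v).
\]
We call $q$ a \emph{hive} if $Dq\ge0$. We always extend $q$ affinely over each triangle, so a hive is a convex function. Adjectives such as integer or half-integer refer to the values at lattice points. Convexity gives the following principle.
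\begin{equation}\label{eq-local}
\parbox{0.82\textwidth}{If $q$ is a hive and $\ell$ is linear, then $\ell-q$ attains its maximum at every lattice point where it is at least as large as at all neighboring lattice points.}
\end{equation}

Let $\tau=(\lambda,\mu,\nu)$ be a triple with $|\lambda|=|\mu|+|\nu|$, each partition having at most $r$ parts. Let $\Delta\subset E^*$ be a domain of side $r$ with vertices $A,B,C$. Define $\beta$ on $\partial\Delta$ as follows. It vanishes at $A$ and is affine on each edge. It drops successively by $\mu_1,\dots,\mu_r$ from $A$ to $B$, by $\nu_1,\dots,\nu_r$ from $B$ to $C$, and by $\lambda_1,\dots,\lambda_r$ from $A$ to $C$.

\begin{theorem}[\cite{KT,Bu}]\label{thm-hive}
The number of integer hives on $\Delta$ with boundary values $\beta$ is $c(\tau)$.
\end{theorem}

In particular, $c(2\tau)$ counts the half-integer hives with boundary values $\beta$. Since a sum of hives is a hive, we also get
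\begin{equation}\label{eq-mono}
c(\tau)\le c(\tau+\sigma)\quad\text{whenever }c(\sigma)>0.
\end{equation}

\subsection{Duality}
Until the end of Section \ref{sec-count}, we fix a triple $\tau$ with $c(2\tau)>0$, and we write $c=c(\tau)$. The Legendre transform of a function $h$ is
\[
h^*(z)=\sup_{\xi}\,\bigl(\langle\xi,z\rangle-h(\xi)\bigr),
\]
where $\xi$ runs over the set on which $h$ is defined. For a hive $h$ on $\Delta$, the corner locus of $h^*$ is the honeycomb of $h$.

\begin{definition}
A function on $\Delta$ is \emph{admissible} if it equals $\beta$ on $\partial\Delta$. A function on $E$ is \emph{admissible} if it equals $\beta^*$ outside a bounded set. A function $F$ on a domain has \emph{level $m$} if $z\mapsto mF(z/m)$ is an integer hive.
\end{definition}

A function of level $m$ is therefore convex and affine on the triangles of side $1/m$. It need not be affine on the unit triangles.

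\begin{lemma}\label{lem-dual}
\begin{enumerate}
\item If $h$ is an admissible hive on $\Delta$ with lattice values in $\frac1m\ZZ$, then $h^*$ is an admissible function of level $m$ on $E$.
\item If $p$ is an admissible hive on $E$ with lattice values in $\frac1m\ZZ$, then $p^*$ is an admissible function of level $m$ on $\Delta$, and is infinite outside $\Delta$.
\item Outside a bounded set, $\beta^*$ is affine on triangles and takes integer values on $\Lambda$.
\end{enumerate}
Consequently, there are exactly $c$ admissible integer hives on $E$.
\end{lemma}

\begin{proof}
The function $h^*$ is the maximum of the affine functions $\langle\xi,\cdot\rangle-h(\xi)$ with $\xi\in\Delta\cap\Lambda^*$. These map $\frac1m\Lambda$ into $\frac1m\ZZ$. By \eqref{eq-local}, the set on which a given $\xi$ attains the maximum is cut out by the inequalities
\[
\langle\xi'-\xi,z\rangle\le h(\xi')-h(\xi),
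\]
where $\xi'$ runs over the neighbors of $\xi$ in $\Delta$. So this set is bounded by lines of the triangulation of side $1/m$, and $h^*$ has level $m$. The set is bounded if $\xi$ is an interior point, so $h^*$ is admissible. This proves (1).

At every point of the corner locus of $h^*$, two neighbors $\xi,\xi'$ both attain the maximum. For a given pair, this happens on a bounded set if $\xi\xi'$ is an interior edge. Otherwise it happens within the line $\langle\xi'-\xi,z\rangle=\beta(\xi')-\beta(\xi)$, which is a line of the unit triangulation. As $\beta$ has integer values at lattice points, (3) follows.

For (2), choose any admissible hive $h$ on $\Delta$. Since $p-h^*$ is bounded, $p^*$ is finite exactly on $\Delta$, and all slopes of $p$ lie in $\Delta$. Let $\xi$ lie on a side of $\Delta$. Then $\langle\xi,z\rangle-p(z)$ does not decrease when $z$ moves in the direction of the outer normal to that side. Its supremum therefore depends only on the values of $p$ outside a bounded set, and so $p^*(\xi)=h^{**}(\xi)=\beta(\xi)$. The level of $p^*$ is found exactly as in (1).

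The last assertion follows from the case $m=1$ and Theorem \ref{thm-hive}, because the Legendre transform is an involution.
\end{proof}

\section{Rounding}\label{sec-round}

In this section we show that a function of level $2$ agrees, at the lattice points, with the average of two integer hives. Everything here applies in either plane.

\subsection{A cubic graph}
For a triangle $T$ and a vertex $u$ of $T$, the \emph{corner} $(T,u)$ is the segment joining the midpoints of the two sides of $T$ at $u$. Four corners meet at the midpoint of an edge $e=uv$. They form two collinear pairs:
\[
\{(T,u),(T',v)\}\quad\text{and}\quad\{(T,v),(T',u)\}.
\]
Let $\Gamma$ be the graph with one \emph{node} for each such pair, hence two nodes for each edge. Its \emph{arcs} are the corners, together with one \emph{rung} for each edge $e$, which joins the two nodes of $e$. Every node has degree $3$. We put
\[
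A(e)=\{(T,x),\ (T',y),\ \text{the rung of }e\}.
\]
Each arc belongs to exactly one of the sets $A(e)$.

A \emph{cycle} is a finite set of arcs that meets every node an even number of times. The cycles form a vector space over $\FF_2$, and each of them is a disjoint union of circuits. Orient the circuits of a cycle $Z$ in any way. Let $f(T,u)$ be $1$ or $-1$ if $Z$ runs through $(T,u)$ counterclockwise or clockwise about $u$, and let it be $0$ if $(T,u)\notin Z$.

\begin{lemma}\label{lem-pot}
There is a unique finitely supported integer function $\phi$ on the lattice such that
\begin{equation}\label{eq-pot}
\phi(u)-\phi(v)=f(T,u)-f(T,v)
\end{equation}
for every triangle $T$ and all vertices $u,v$ of $T$. It satisfies
\begin{equation}\label{eq-Dphi}
|D\phi(e)|\le|Z\cap A(e)|\le3.
\end{equation}
\end{lemma}

\begin{proof}
Direct each corner counterclockwise about its vertex. At the midpoint of $e$, both corners of one collinear pair point inward and both corners of the other point outward. Conservation of flow at the two nodes gives
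\[
f(T,u)+f(T',v)=f(T,v)+f(T',u),
\]
and this number is, up to sign, the flow through the rung. So the right side of \eqref{eq-pot} is the same for $T$ and $T'$. It sums to zero around each triangle and vanishes far away, so $\phi$ exists and is unique. Finally,
\[
D\phi(e)=f(T,x)+f(T',y)-\bigl(f(T,u)+f(T',v)\bigr),
\]
which gives \eqref{eq-Dphi}.
\end{proof}

We call $\phi$ a \emph{potential} of $Z$. Its reduction modulo $2$ does not depend on the orientation. We denote this reduction by $\pi(Z)$; the map $\pi$ is $\FF_2$-linear.

\subsection{Weights}
Let $F$ be a function of level $2$ on a domain. We assume that $F$ is \emph{integral at the boundary}. For a bounded domain, this means that $F$ is affine on the boundary edges and has integer values at their ends. For the whole plane, it means that outside a bounded set $F$ is affine on triangles and has integer values at lattice points. Admissible functions have this property, by Lemma \ref{lem-dual}(3).

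Let $q$ be the restriction of $F$ to the lattice points. Write $F_u$ for $F(u)$ and $F_{uv}$ for the value at the midpoint of $uv$. Define
\[
W(uv)=2(F_u+F_v-2F_{uv}),\qquad w(T,x)=2(F_x+F_{uv}-F_{xu}-F_{xv}).
\]
Since $F$ has level $2$, the numbers $w(T,x)$ are nonnegative integers. Also,
\begin{equation}\label{eq-W}
w(T,u)+w(T,v)=W(uv)\equiv2q(u)-2q(v)\pmod 2.
\end{equation}
If the domain is bounded, then $W$ vanishes on the boundary edges. The corners that end on the boundary then have weight zero, and we give weight zero to all corners outside the domain. Fix a labelling $u,v,T,T'$ for each edge $e$, once and for all, and give its rung the weight
\[
t(e)=w(T,u)-w(T',v)=w(T',u)-w(T,v).
\]
We have now defined a finitely supported integer function $w$ on the arcs of $\Gamma$.

\begin{lemma}\label{lem-weights}
\begin{enumerate}
\item The function $F$ is determined by $q$ and $w$.
\item At each node, the three weights satisfy a linear relation with coefficients $\pm1$ that does not depend on $F$.
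\item For every interior edge $e$, we have $\sum_{a\in A(e)}|w(a)|\le2Dq(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements follow from \eqref{eq-W} and the definition of $t(e)$. Convexity of $F$ across the half of $e$ that contains $u$ says that $F_{ux}+F_{uy}\ge F_u+F_{uv}$. This can be rewritten as
\[
W(ux)+W(uy)-W(uv)\le2Dq(e).
\]
By \eqref{eq-W}, the left side equals $w(T,x)+w(T',y)+t(e)$. The other half of $e$ gives the same inequality with $-t(e)$ in place of $t(e)$.
\end{proof}

\begin{proposition}\label{prop-round}
With $F$ and $q$ as above, there is a potential $\phi$ of a cycle such that $q+\frac12\phi$ and $q-\frac12\phi$ are integer hives. They agree with $F$ on the boundary of the domain, or outside a bounded set if the domain is the plane.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-weights}(2), the arcs of odd weight form a cycle $Z$. Let $\phi$ be a potential of $Z$. It vanishes on the boundary, since $Z$ contains no corner outside the domain. By \eqref{eq-pot} and \eqref{eq-W}, the function $\phi-2q$ is constant modulo $2$. It is even on the boundary, or far away, so $q\pm\frac12\phi$ has integer values. By \eqref{eq-Dphi} and Lemma \ref{lem-weights}(3),
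\[
|D\phi(e)|\le\sum_{a\in A(e)}|w(a)|\le2Dq(e).
\]
Hence both functions are hives.
\end{proof}

\begin{corollary}\label{cor-round}
An admissible function of level $2^j$, on $E$ or on $\Delta$, agrees at the lattice points with the average of $2^j$ admissible integer hives. In particular, such functions have at most $c^{2^j}$ different restrictions to the lattice.
\end{corollary}

\begin{proof}
Let $F$ be admissible of level $2m$. Then $z\mapsto mF(z/m)$ has level $2$ and is integral at the boundary. Apply Proposition \ref{prop-round} to it and scale back. We get two admissible functions of level $m$ whose average agrees with $F$ on the lattice of side $1/m$. Now use induction on $j$.
\end{proof}

\begin{example}
Restriction to the lattice does lose information. Let $\ell(z)=\langle d,z\rangle$, where $d$ is a shortest nonzero vector of $\Lambda^*$. The functions
\[
\max(0,\ell)+\max(0,\ell-1)\quad\text{and}\quad 2\max(0,\ell-\tfrac12)
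\]
agree on $\Lambda$. So the restriction cannot tell two adjacent lines of a honeycomb from a double line halfway between them.
\end{example}

\section{Counting the functions with a given restriction}\label{sec-count}

Let $q$ be the restriction to $\Lambda$ of some admissible function of level $2$ on $E$. By Proposition \ref{prop-round}, $q$ is an admissible half-integer hive, and $c\ge1$. Put $s=Dq$. Let $\cS$ be the set of all $h^*$ that restrict to $q$, where $h$ runs over the admissible half-integer hives on $\Delta$. We assume that $\cS$ is not empty, and we identify its elements with their weight functions $w$. Our goal is to bound $|\cS|$ by a power of $c$.

For an arc $a$ of $\Gamma$, let
\[
J(a)=\max\bigl\{\,|w(a)-w'(a)| : w,w'\in\cS\cup\{0\}\bigr\}.
\]
This is a finitely supported integer function. If $a$ is a corner, then $J(a)$ is the largest value of $w(a)$. Lemma \ref{lem-weights} gives two further facts:
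\begin{gather}
\text{at each node, each value of $J$ is at most the sum of the other two;}\label{eq-tri}\\
\text{on $A(e)$, we have $J\le2s(e)$ on the corners and $J\le4s(e)$ on the rung.}\label{eq-cap}
\end{gather}
For $k\ge0$, let $\Gamma_k$ be the finite graph formed by the arcs with $J(a)\ge2^k$. Let $b_k$ be the dimension of its space of cycles, and let $g_k$ be the rank of $\pi$ on that space. Clearly $g_k\le g_0$. For each $k$ we fix a set $\Psi_k$ of $2^{g_k}$ potentials of cycles of $\Gamma_k$ that are pairwise distinct modulo $2$.

\subsection{An upper bound}

\begin{proposition}\label{prop-upper}
We have $\log|\cS|\le15g_0+3\sum_{k\ge1}g_k$.
\end{proposition}

\begin{proof}
Suppose that $w,w'\in\cS$ are congruent modulo $2^k$. Then $(w-w')/2^k$ is supported on $\Gamma_k$, and its reduction modulo $2$ is a cycle by Lemma \ref{lem-weights}(2). So each class of $\cS$ modulo $2^k$ splits into at most $2^{b_k}$ classes modulo $2^{k+1}$. For large $k$ the classes are single elements. Therefore
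\begin{equation}\label{eq-digits}
\log|\cS|\le\sum_{k\ge0}b_k.
\end{equation}

Let $B_k$ and $L_k$ be the numbers of nodes of degree $3$ and of degree $1$ in $\Gamma_k$. In this graph, the number of arcs minus the number of nodes is $(B_k-L_k)/2$. Hence $B_k\le2b_k+L_k$. By \eqref{eq-tri}, $L_0=0$.

Consider a node of degree $1$ in $\Gamma_k$, with $k\ge1$. The values of $J$ at this node satisfy $J_1\ge2^k>J_2\ge J_3$. By \eqref{eq-tri}, we have $J_3>0$ and $J_1<2^{k+1}$. So the node has degree $3$ in $\Gamma_0$, and it determines $k$. It follows that $\sum_kL_k\le B_0$. Thus
\begin{equation}\label{eq-branch}
B_0\le2b_0\quad\text{and}\quad\sum_{k\ge0}B_k\le2b_0+2\sum_{k\ge0}b_k.
\end{equation}

Next, we describe the kernel of $\pi$. By \eqref{eq-pot}, a cycle lies in the kernel exactly when it contains all or none of the three corners of each triangle. It then contains the rung of $e$ exactly when it contains the corners of just one of $T$ and $T'$. Call a triangle \emph{full} if its three corners lie in $\Gamma_k$. Join two adjacent triangles of the plane whenever the rung of their common edge does not lie in $\Gamma_k$. A \emph{cluster} is a finite connected component, for this relation, that consists of full triangles. The cycles of $\Gamma_k$ in the kernel of $\pi$ correspond to the unions of clusters. So there are $b_k-g_k$ clusters.

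Each cluster has at least three boundary edges. Let $e=uv$ be one of them, with $T$ in the cluster. The rung of $e$ and the corners $(T,u)$ and $(T,v)$ lie in $\Gamma_k$. Choose $w\in\cS$ with $w(T,u)\ge2^k$. By \eqref{eq-W},
\[
w(T',u)+w(T',v)\ge2^k.
\]
So one of the two nodes of $e$ has degree $3$ in $\Gamma_{k'}$, where $k'=\max(k-1,0)$. If $e$ lies on the boundary of two clusters, then $T'$ is also full, and both nodes have degree $3$. We conclude that
\[
3(b_k-g_k)\le B_{k'}.
\]

For $k=0$, this and \eqref{eq-branch} give $b_0\le3g_0$. Summing over $k\ge1$ and using \eqref{eq-branch} again, we obtain
\[
\sum_{k\ge1}b_k\le4b_0+3\sum_{k\ge1}g_k.
\]
The proposition now follows from \eqref{eq-digits}.
\end{proof}

\subsection{Cycles of large capacity}
Where $J$ is large, potentials can simply be added to an integer hive.

\begin{proposition}\label{prop-large}
We have $\sum_{k\ge5}g_k\le\log c$.
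\end{proposition}

\begin{proof}
Proposition \ref{prop-round} and \eqref{eq-Dphi} provide an admissible integer hive $R$ on $E$ with $DR\ge s-\frac32$. Consider the functions
\[
\psi=\sum_{k\ge5}2^{k-5}\psi_k,\qquad\psi_k\in\Psi_k.
\]
The reduction of $\psi$ modulo $2$ determines $\psi_5$. Subtracting $\psi_5$ and dividing by $2$, we recover $\psi_6$ in the same way, and so on. Hence these functions are all different.

An arc $a$ lies in $\Gamma_k$ only if $2^k\le J(a)$, and the sum of $2^{k-5}$ over all such $k\ge5$ is at most $J(a)/16$. By \eqref{eq-Dphi} and \eqref{eq-cap},
\[
|D\psi(e)|\le\frac1{16}\sum_{a\in A(e)}J(a)\le\frac{s(e)}2.
\]
Moreover, if $D\psi(e)\ne0$, then $J(a)\ge32$ for some $a\in A(e)$, and so $s(e)\ge8$. Therefore each $R+\psi$ is an admissible integer hive. There are only $c$ such hives, by Lemma \ref{lem-dual}.
\end{proof}

\subsection{Cycles of small capacity}
The preceding argument fails for $\Gamma_0$. The arcs of $A(e)$ may owe their presence in $\Gamma_0$ to different elements of $\cS$, and $s(e)$ need not leave room for all of them at once. We will add only a fraction of a potential, and then round on $\Delta$.

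Two lemmas are needed. The first is a variant of the Sauer-Shelah lemma (compare \cite{HL}). For a set $\cF$ of words of the same length, let $d(\cF)$ be the number of different sets of the form $\{i:a_i\ne a'_i\}$, with $a,a'\in\cF$.

\begin{lemma}\label{lem-words}
If at most $31$ letters occur in each position, then $|\cF|\le d(\cF)^5$.
\end{lemma}

\begin{proof}
We use induction on the length, the case of length zero being clear. Let $\cF'$ be the set of words obtained by deleting the last letter. For a letter $\alpha$, let $\cF_\alpha\subseteq\cF'$ consist of the words that can be completed both by $\alpha$ and by some other letter. Choose $\alpha$ so that $\cF_\alpha$ is as large as possible. Then
\[
|\cF|\le|\cF'|+31|\cF_\alpha|.
\]
Put $d'=d(\cF')$ and $d''=d(\cF_\alpha)$, so that $d''\le d'$. Two words of $\cF_\alpha$ can be completed so as to agree in the last position, and also so as to disagree there. Hence $d(\cF)\ge d'+d''$. By induction,
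\[
|\cF|\le(d')^5+31(d'')^5\le(d'+d'')^5.\qedhere
\]
\end{proof}

For the second lemma, call the maximal sets on which the hive $q$ is affine its \emph{regions}. They are convex polygons, possibly unbounded, with sides along lattice lines. For $\xi\in\Delta\cap\Lambda^*$, let $M_\xi$ be the set of lattice points at which $\langle\xi,\cdot\rangle-q$ attains its maximum. This set is nonempty and lies in a single region.

\begin{lemma}\label{lem-vanish}
Let $\chi$ be a finitely supported function on $\Lambda$ that is affine on every region. If $\chi$ vanishes on $M_\xi$ for every $\xi\in\Delta\cap\Lambda^*$, then $\chi=0$.
\end{lemma}

\begin{proof}
The function $\chi$ vanishes on the unbounded regions. So it suffices to show that it vanishes at each vertex $z$ of the subdivision into regions. Let $C_z\subseteq\Delta$ be the set of $\xi$ for which $\langle\xi,\cdot\rangle-q$ attains its maximum at $z$. This is a convex polygon whose vertices are the slopes of the regions at $z$. It is a union of triangles of side $\frac12$, because $q^*$ has level $2$.

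Suppose that $\chi(z)\ne0$. Then $C_z$ contains no point of $\Lambda^*$. Of the four triangles of side $\frac12$ in a unit triangle, only the middle one avoids $\Lambda^*$, and no two middle triangles share a side. Hence $C_z$ is a single middle triangle.

Let $\eta$ be a vertex of $C_z$, and let $P$ be the region of slope $\eta$. It is bounded, since $\chi$ does not vanish on it. Its angle at $z$ is $120^\circ$. A triangle with sides along lattice lines is equilateral, so $P$ has at least four vertices. The nonzero affine function $\chi|_P$ vanishes at no more than two of them. Thus $P$ has a vertex $z'\ne z$ with $\chi(z')\ne0$. Then $C_{z'}$ is another middle triangle with vertex $\eta$, so it is the reflection of $C_z$ in the point $\eta$.

We have found a finite nonempty family of triangles which contains the reflection of each member in each of its vertices. This is impossible, as one sees by taking a vertex at which a generic linear function is largest.
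\end{proof}

\begin{proposition}\label{prop-small}
We have $g_0\le176\log c$.
\end{proposition}

\begin{proof}
By \eqref{eq-Dphi} and \eqref{eq-cap}, each $\psi\in\Psi_0$ has $D\psi(e)=0$ whenever $s(e)=0$. So it is affine on every region. Let $\chi=\psi-\psi'$ with $\psi,\psi'\in\Psi_0$. By Lemma \ref{lem-pot}, we have $|D\chi|\le6$, and $\chi$ changes by at most $4$ along an edge. Since the nonzero values of $s$ are at least $\frac12$, the function
\[
p=q+\tfrac1{16}\chi
\]
is an admissible hive on $E$ with lattice values in $\frac1{16}\ZZ$.

We claim that, for $\xi\in\Delta\cap\Lambda^*$,
\begin{equation}\label{eq-min}
p^*(\xi)=q^*(\xi)-\tfrac1{16}\min_{M_\xi}\chi.
\end{equation}
Choose $z\in M_\xi$ at which $\chi$ is smallest. Passing from $z$ to a neighbor in $M_\xi$ cannot increase $\langle\xi,\cdot\rangle-p$. Passing to a neighbor outside $M_\xi$ lowers $\langle\xi,\cdot\rangle-q$ by at least $\frac12$, and changes $\frac1{16}\chi$ by at most $\frac14$. So $\langle\xi,\cdot\rangle-p$ attains its maximum at $z$, by \eqref{eq-local}. This proves the claim.

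By Lemma \ref{lem-dual}(2), $p^*$ is an admissible function of level $16$ on $\Delta$. Corollary \ref{cor-round} and \eqref{eq-min} now show that the vector
\[
m(\chi)=\Bigl(\min_{M_\xi}\chi\Bigr)_{\xi\in\Delta\cap\Lambda^*}
\]
takes at most $c^{16}$ values as $\psi$ and $\psi'$ vary.

Attach to each $\psi\in\Psi_0$ a word whose positions are the points $\xi\in\Delta\cap\Lambda^*$. The letter in position $\xi$ is the restriction of $\psi$ to $M_\xi$, taken modulo constants. This letter is determined by the slope of $\psi$ on one fixed triangle of a region containing $M_\xi$. By \eqref{eq-pot}, at most $27$ letters occur in each position.

The words of $\psi$ and $\psi'$ differ in position $\xi$ exactly when $\chi$ is not constant on $M_\xi$. The set of these positions can be read off from $m(\chi)$ and $m(-\chi)$, so there are at most $c^{32}$ such sets. By Lemma \ref{lem-words}, there are at most $c^{160}$ different words.

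Finally, fix $\psi'$ and let $\psi$ run over the elements of $\Psi_0$ that have the same word. Then $\chi$ is constant on each $M_\xi$, so $m(\chi)$ determines $\psi$ on all the sets $M_\xi$. By Lemma \ref{lem-vanish}, it determines $\psi$. Hence each word comes from at most $c^{16}$ elements, and $2^{g_0}=|\Psi_0|\le c^{176}$.
\end{proof}

\section{Log-concavity up to a power}\label{sec-proof}

We now prove the main theorem and record some of its consequences.

\subsection{Littlewood-Richardson coefficients}

\begin{proof}[Proof of Theorem \ref{thm-main}]
For (1), we may assume that $c(2\tau)>0$. The Legendre transform maps the $c(2\tau)$ admissible half-integer hives on $\Delta$ injectively to admissible functions of level $2$ on $E$. By Corollary \ref{cor-round}, these functions have at most $c^2$ different restrictions $q$ to $\Lambda$. For each such $q$, Propositions \ref{prop-upper}, \ref{prop-large} and \ref{prop-small} give
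\[
\log|\cS|\le15g_0+3(4g_0+\log c)\le(27\cdot176+3)\log c=4755\log c.
\]
Therefore $c(2\tau)\le c^{4757}$.

For (2), we may assume that $c(\tau')$ and $c(\tau'')$ are both positive. By \eqref{eq-mono}, each of them is at most $c(2\tau)$, and (1) applies.

For (3), the case $c(\tau)=0$ is the saturation theorem \cite{KT}. Otherwise choose $j$ with $N\le2^j<2N$. By \eqref{eq-mono} and (1),
\[
c(N\tau)\le c(2^j\tau)\le c(\tau)^{5000^j}.
\]
Since $5000^j\le2^{13j}\le(2N)^{13}$, the proof is complete.
\end{proof}

The theorem also covers points other than the midpoint.

\begin{corollary}
Let $\tau,\tau',\tau''$ be triples of partitions with $c(\tau')>0$ and $c(\tau'')>0$. If $\tau=t\tau'+(1-t)\tau''$ for a rational number $0<t<1$, then
\[
\log c(\tau)\ge(t/4)^{13}\log c(\tau').
\]
\end{corollary}

\begin{proof}
Let $N=\lceil1/t\rceil$, so that $N\le2/t$. The triple $N\tau-\tau'$ is integral, and it is a nonnegative rational combination of $\tau'$ and $\tau''$. By \eqref{eq-mono} and saturation, $c(N\tau-\tau')>0$. Hence $c(\tau')\le c(N\tau)$, and we apply Theorem \ref{thm-main}(3).
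\end{proof}

\subsection{Parabolic Kostka numbers}
For a partition $\lambda$ and a sequence $R=(R_1,\dots,R_m)$ of rectangular partitions, the parabolic Kostka number is $K_{\lambda,R}=c^\lambda_{R_1,\dots,R_m}$. The log-concavity conjecture for these numbers (see \cite[Conjecture 6.17]{Kir}) was also disproved in \cite{CDW}. It can be repaired in the same way.

\begin{corollary}\label{cor-multi}
For every $m$, Theorem \ref{thm-main} holds with the same constants for $c^\gamma_{\lambda(1),\dots,\lambda(m)}$, viewed as a function of $(\gamma,\lambda(1),\dots,\lambda(m))$. In particular,
\[
K_{(N+1)\lambda,(N+1)R}\cdot K_{(N-1)\lambda,(N-1)R}\le(K_{N\lambda,NR})^{10000}
\]
for all $\lambda$, $R$ and $N\ge1$.
\end{corollary}

\begin{proof}
We use the standard reduction of \cite{Zel}. Fix a bound $r$ on the number of parts. Place the diagrams of $\lambda(1),\dots,\lambda(m)$ from the upper right to the lower left, each in its own $r$ rows and with no two sharing a column. More precisely, shift $\lambda(i)$ to the right by $\sum_{j>i}\lambda(j)_1$. The result is a skew shape $\alpha/\delta$ with $s_{\alpha/\delta}=s_{\lambda(1)}\cdots s_{\lambda(m)}$. So the coefficient in question is $c^\alpha_{\delta,\gamma}$, and $\alpha$ and $\delta$ depend linearly on the $\lambda(i)$.
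\end{proof}

\subsection{The exponent}

\begin{remark}\label{rmk-lower}
The exponent in Theorem \ref{thm-main}(3) cannot be made smaller than $N^2$. This follows from the dimension count of \cite[Section 3.4]{CDW}. Let $r\ge4$ and $g=\binom{r-1}{2}$. The dimension vector $d$ of three complete flags in an $r$-dimensional space has Euler form $\langle d,d\rangle=1-g<0$. It is stable for the weight given by a triple $\sigma$ in the interior of the Littlewood-Richardson cone. By \emph{loc.~cit.}, the semi-invariants of $n$ times this weight on representations of dimension $Nd$ form a space whose dimension is a polynomial in $n$ of degree $1+N^2(g-1)$.

This dimension is the coefficient of the triple obtained from $n\sigma$ by repeating each part $N$ times. After conjugating the partitions, it equals $c(N\tau_n)$, where $\tau_n$ is the conjugate of $n\sigma$. Thus
\[
\lim_{n\to\infty}\frac{\log c(N\tau_n)}{\log c(\tau_n)}=\frac{1+N^2(g-1)}{g},
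\]
and the right side tends to $N^2$ as $r$ grows.
\end{remark}

We believe that these examples are the worst ones.

\begin{conjecture}
For every triple $\tau$ and every $N\ge1$, we have $c(N\tau)\le c(\tau)^{N^2}$.
\end{conjecture}

\begin{remark}
Theorem \ref{thm-main} does not extend to all reductive groups. The third tensor power of the standard representation of $\operatorname{SO}(5)$ has no invariants. The third tensor power of its traceless symmetric square has one, given by the trace of a product of three matrices. So no exponent works for that group.
\end{remark}

\end{document}
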